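\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Dcal}{\mathcal{D}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Res}{Res}

\title{Heights of curves with real multiplication\\ and fourth moments of modular forms}
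\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if the Jacobian of a curve has maximal real multiplication, then the self-intersection of its admissible dualising sheaf is a sum of N\'eron--Tate heights of Chow--Heegner points and of explicit local energies. The same computation, carried out on a modular curve for one newform at a time, controls $L^4$-norms. We obtain the conjectured bound $\|f\|_4\ll_\varepsilon N^\varepsilon$ for every newform $f$ of weight two and level $N$, and an absolute bound for the $L^4$-norms of Hecke eigenfunctions on supersingular elliptic curves. The only analytic input is an estimate for a Rankin--Selberg integral near its pole.
\end{abstract}

\tableofcontents

\section{Introduction}

The arithmetic Hodge index theorem describes the self-intersection of a metrised line bundle $D$ of degree zero on a curve $X$ over a number field $K$. It takes the form
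\begin{equation}\label{hodge}
-D^2=\langle [D],[D]\rangle+\sum_v n_v\,\Ecal_v(c_1(D)_v).
\end{equation}
The first term is a N\'eron--Tate height on the Jacobian $J$ of $X$, and $\Ecal_v$ is the Dirichlet energy of the curvature at the place $v$ (see \S\ref{reminders}). All the terms on the right are non-negative, so an evaluation of $D^2$ bounds each of them.

This paper applies \eqref{hodge} to line bundles attached to single differential forms. We say that $X$, of genus $g$, has \emph{maximal real multiplication} if $\End(J)\otimes\R$ contains $g$ nonzero orthogonal idempotents $e_1,\dots,e_g$ fixed by the Rosati involution. This holds when $\End(J)\otimes\Q$ contains a product of totally real fields of total degree $g$, and in particular for $X_0(N)$. Each $e_i$ determines a Chow--Heegner point $P_i\in J(K)\otimes\R$ and a probability measure $\mu_{i,v}$ at each place (Definition \ref{defmain}). At an archimedean place, $\mu_{i,v}$ is the mass distribution of the holomorphic form fixed by $e_i$. The average $\mu_v$ of the $\mu_{i,v}$ is the canonical measure of Arakelov and Zhang.

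Our first result computes the self-intersection of Zhang's admissible dualising sheaf $\omega_a$ \cite{Zh93} from these data.

\begin{Theorem}\label{thm1}
If $X$ has genus $g\ge2$ and maximal real multiplication, then
\[
\omega_a^2=(g-1)\sum_{i=1}^g\Big(\langle P_i,P_i\rangle+4\sum_v n_v\,\Ecal_v(\mu_{i,v}-\mu_v)\Big).
\]
\end{Theorem}

On a modular curve, the cusps make it possible to treat each idempotent separately. This leads to the $L^4$-norm problem. For a newform $f$ of weight two on $\Gamma_1(N)$, put
\[
\|f\|_4^4=\int|yf|^4\Big/\Big(\int|yf|^2\Big)^2,
\]
where the integrals are taken against the hyperbolic probability measure. It is conjectured that $\|f\|_4\ll_\varepsilon N^\varepsilon$ in any fixed weight. Blomer \cite{Blo} proved a bound of this strength on average over Maass forms of prime level. For an individual newform of prime level and large fixed weight, Buttcane and Khan \cite{BK} obtained a bound of the shape $\|f\|_4^4\ll N^{1/4-\delta}$. For the weight and eigenvalue aspects, see \cite{BKY} and \cite{Ki}.

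The problem has a discrete counterpart. Suppose that $f$ has trivial character and that $N=pM$, with $p$ a prime not dividing $M$. Let $\Sigma$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\mathbb F}_p$ with a cyclic subgroup of order $M$. Give it the probability measure $\sigma$ proportional to $1/\#\operatorname{Aut}$. There is a real function $\phi_f$ on $\Sigma$, unique up to sign, with the Hecke eigenvalues of $f$ and with $\int\phi_f^2\,d\sigma=1$.

\begin{Theorem}\label{thm2}
Let $f$ be a newform of weight two, level $N$ and arbitrary character.
\begin{enumerate}
\item We have $\|f\|_4\ll_\varepsilon N^\varepsilon$. If $f$ does not have complex multiplication, then $\|f\|_4^4\ll\log N$.
\item If the character is trivial and $p$ divides $N$ exactly once, then
\[
\int_\Sigma\phi_f^4\,d\sigma\ll\frac{\log N}{\log p}.
\]
In particular, for prime level the fourth moment of $\phi_f$ is bounded by an absolute constant.
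\end{enumerate}
\end{Theorem}

\begin{Remark}\hspace*{\fill}
\begin{itemize}
\item For prime level, part 2 is sharp up to the constant. It gives $\|\phi_f\|_\infty\ll p^{1/4}$, which removes the factor $p^\varepsilon$ from this case of the bound of Khayutin, Nelson and Steiner \cite{KNS}. By the Paley--Zygmund inequality, it also shows that $|\phi_f|\ge 1/2$ on a positive proportion of $\Sigma$, for every $f$.
\item By the Gross--Kudla formula \cite{GK}, part 2 implies
\[
\sum_h L(\tfrac12,f\times f\times h)\ll_\varepsilon p^{1+\varepsilon},
\]
where $f$ and $h$ are newforms of weight two on $\Gamma_0(p)$ and $f$ is held fixed. This is the Lindel\"of hypothesis on average, for a family of size about $p$ and conductor $p^5$.
\item The method is limited to weight two, and it gives upper bounds only. We do not prove the asymptotic values predicted by the random wave model, and the logarithm in part 1 is presumably unnecessary.
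\end{itemize}
\end{Remark}

The proof of Theorem \ref{thm2} uses no trace formula and no central $L$-value. It has two steps.
\begin{itemize}
\item Formula \eqref{hodge} bounds the energy of the measure attached to $f$, at every place, by the average of $\log^+|j|$ against $|f|^2$. This average is a Rankin--Selberg integral, up to a constant factor.
\item The energy at infinity controls $\|f\|_4$, and the energy at $p$ controls the fourth moment of $\phi_f$.
\end{itemize}

\subsection{Chow--Heegner points and energies}

Let $t\in\End(J)\otimes\R$ be symmetric, and embed $X$ in $J$. There is a canonically metrised $\R$-line bundle $M_t$ on $X$ whose height function is $x\mapsto\langle x,tx\rangle$. If $t$ is an idempotent, then $M_t^2\ge0$. If $t$ comes from a map to an elliptic curve, then $M_t^2=0$, because an elliptic curve has canonical height zero. The following proposition says that this vanishing persists for irrational idempotents, for which there is no such map.

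\begin{Proposition}\label{propzero}
If $X$ has maximal real multiplication, then $M_{e_i}^2=0$ for every $i$.
\end{Proposition}

Theorem \ref{thm1} follows on comparing each $M_{e_i}$ with $\omega_a$. On a modular curve we compare it with the pull-back of $\Ocal(1)$ by $j$ instead.

Let $X$ be $X_0(N)$ or $X_1(N)$, in the model over $\Q$ for which the cusp $\infty$ is rational, and use this cusp to embed $X$ in $J$. Let $d$ be the degree of $j$. Let $\beta_v$ be $1/d$ times the pull-back by $j$ of the uniform probability measure on the unit circle if $v=\infty$, and of the Dirac mass at the Gauss point otherwise.

\begin{Proposition}\label{propmod}
Let $t\in\End(J)\otimes\R$ be a symmetric idempotent of rank $r\ge1$, with associated measures $\mu_{t,v}$. Let $Q_t\in J(\Q)\otimes\R$ be the class of $M_t/2r-j^*\Ocal(1)/d$. Then
\[
\langle Q_t,Q_t\rangle+\sum_v\Ecal_v(\mu_{t,v}-\beta_v)\le\frac2d\int_{X(\C)}\log^+|j|\,d\mu_{t,\infty}.
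\]
Equality holds if $X=X_0(N)$ and $t$ is the projection onto a newform of level $N$.
\end{Proposition}

It remains to estimate the right-hand side. Let $\mu_f$ be the probability measure proportional to $|f|^2\,dx\,dy$, and put
\[
A(f)=\int\log^+|j|\,d\mu_f .
\]
This does not depend on the modular curve on which $f$ is considered.

\begin{Proposition}\label{propan}
For every newform $f$ of weight two and level $N$, we have $A(f)\ll_\varepsilon N^\varepsilon$. If $f$ does not have complex multiplication, then $A(f)\ll\log N$.
\end{Proposition}

Several ingredients have earlier counterparts. Measuring the distance between two nef metrised line bundles by the square of their difference is the principle of the Arakelov--Zhang pairing \cite{PST}. DeMarco and Mavraki \cite{DM} use it with real coefficients on elliptic surfaces. Chow--Heegner points are studied in \cite{DRS}, and \cite[\S2]{DLF} compares their definition by correspondences with the one by symmetric line bundles used here. Qiu \cite{Qiu} uses real multiplication to prove a vanishing theorem in the Chow group, for the Faber--Pandharipande cycle. Rankin--Selberg integrals enter the Arakelov theory of $X_0(N)$ in \cite{AU} and \cite{MU}, where they serve to estimate $\omega^2$, and Parent \cite{Par} compares the $j$-height with N\'eron--Tate heights on quotients of $J_0(p)$.

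Section \ref{secbundles} constructs the line bundles $M_t$. Section \ref{secomega} proves Proposition \ref{propzero} and Theorem \ref{thm1}. Section \ref{secmod} proves Proposition \ref{propmod} and deduces Theorem \ref{thm2} from Proposition \ref{propan}, which is proved in Section \ref{secan}. An appendix computes the curvature of $M_t$ along the edges of a reduction graph.

\subsection{Notation and conventions}

\begin{itemize}
\item $X$ is a smooth projective geometrically connected curve of genus $g\ge1$ over $K$, and $\End(J)$ is the ring of endomorphisms defined over $K$.
\item Absolute values extend the usual ones on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. Heights and intersection numbers are therefore unchanged by enlarging $K$.
\item $X_v$ is the Riemann surface, or the Berkovich curve over $\C_v$, attached to $v$. An edge of a reduction graph with local equation $xy=a$ has length $-\log|a|_v$.
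\item $\langle\ ,\ \rangle$ is the N\'eron--Tate pairing given by the Poincar\'e bundle and the principal polarisation.
\item The Rosati involution is written $\dagger$, and $t$ is \emph{symmetric} if $t^\dagger=t$. The trace, rank and positivity of a symmetric element refer to its action on holomorphic differentials.
\item Implied constants are absolute unless a dependence is indicated.
\end{itemize}

\section{Line bundles attached to symmetric endomorphisms}\label{secbundles}

\subsection{Reminders on adelic line bundles}\label{reminders}

We use Zhang's integrable adelic line bundles \cite{Zh95} and their curvature measures $c_1(L)_v$ (see \cite{CLT}). Intersection numbers are multilinear and satisfy the projection formula. We extend all these notions by linearity to real combinations of line bundles. If $s$ is a nonzero section of $L'$ on $X$, then
\begin{equation}\label{induction}
L\cdot L'=h_L(\operatorname{div}s)-\sum_vn_v\int_{X_v}\log\|s\|_v\;c_1(L)_v .
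\end{equation}

For a function $u$ on $X_v$, put $\Dcal(u)=\frac1{2\pi}\int|\nabla u|^2$ if $v$ is archimedean. If $v$ is finite and $u$ factors through the retraction onto a finite subgraph $\Gamma$, put $\Dcal(u)=\int_\Gamma u'(x)^2dx$. The \emph{energy} of a measure $\nu=dd^c\varphi$ of total mass zero is
\[
\Ecal_v(\nu)=-\int\varphi\,d\nu=\Dcal(\varphi).
\]
All the potentials $\varphi$ which occur below are Lipschitz, and at finite places they factor through a finite graph. For Lipschitz $u$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big(\int u\,d\nu\Big)^2\le\Dcal(u)\,\Ecal_v(\nu).
\end{equation}

We recall why \eqref{hodge} holds (see also \cite{YZ}). The line bundle underlying $D$ has an adelic metric $D_0$ with zero curvature, and $D_0^2=-\langle[D],[D]\rangle$ by the theorem of Faltings and Hriljac. The difference $D-D_0$ is the trivial bundle, with metrics $-\log\|1\|_v=\varphi_v$. By \eqref{induction}, it is orthogonal to $D_0$ and has square $-\sum_vn_v\Dcal(\varphi_v)$.

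\subsection{The line bundles $M_t$ and their measures}

Let $\lambda$ be the principal polarisation of $J$ and $\mathcal P$ the Poincar\'e bundle. For symmetric $t\in\End(J)$, the line bundle $\Lcal_t=(1,\lambda t)^*\mathcal P$ is symmetric and rigidified at the origin. We give it its canonical adelic metric. It is additive in $t$, its height function is $P\mapsto\langle P,tP\rangle$, and
\[
a^*\Lcal_t=\Lcal_{a^\dagger ta}\qquad(a\in\End(J)).
\]
We extend the definition by linearity to symmetric $t\in\End(J)\otimes\R$.

Choose a divisor class $b$ of degree one, enlarging $K$ if necessary. Let $\iota(x)=x-b$ and put $M_t=\iota^*\Lcal_t$. Then $\deg M_t=2\tr t$. Changing $b$ changes $M_t$ by a line bundle with zero curvature, so the measures $c_1(M_t)_v$ do not depend on $b$.

We have $c_1(M_1)_v=2g\,\mu_v$, where $\mu_v$ is the canonical measure (\cite{Zh93}, \cite{Hei}). At a finite place, $\mu_v$ is a sum of point masses at the vertices of positive genus of the reduction graph and of multiples of Lebesgue measure on the edges which lie on a cycle.

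\begin{Lemma}\label{lempos}
If $t\ge0$, then $M_t^2\ge0$ and $c_1(M_t)_v\ge0$. If $0\le t\le1$, then $c_1(M_t)_v\le2g\,\mu_v$.
\end{Lemma}

\begin{proof}
If $t$ is integral and positive definite, then $\Lcal_t$ is ample. Its canonical metric is then semipositive, and subvarieties have non-negative height \cite[\S2]{Zh95}. Both conclusions are preserved by positive scaling and by limits in the finite-dimensional space of symmetric elements. This proves the first assertion. The second follows by applying the first to $1-t$.
\end{proof}

\begin{Definition}\label{defmain}
For a symmetric idempotent $t$ of rank $r\ge1$, the \emph{measure of $t$} at $v$ is the probability measure
\[
\mu_{t,v}=\frac1{2r}\,c_1(M_t)_v .
\]
Suppose that $g\ge2$ and take $b=\xi$, where $(2g-2)\xi$ is the canonical class. The \emph{Chow--Heegner point} of $t$ is the class $P_t$ of $M_t-2r\xi$. It is Galois invariant and independent of the choice of $\xi$, so it lies in $J(K)\otimes\R$. For $t=e_i$ we write $\mu_{i,v}$ and $P_i$.
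\end{Definition}

At an archimedean place, the curvature of $\Lcal_t$ is the translation-invariant form defined by $t$. Hence, if $\eta_1,\dots,\eta_r$ is an orthonormal basis of the differentials fixed by $t$, then
\begin{equation}\label{archmeasure}
\mu_{t,v}=\frac1r\sum_{k=1}^r\frac i2\,\eta_k\wedge\overline{\eta_k}.
\end{equation}

\section{Proof of the formula for $\omega_a^2$}\label{secomega}

\begin{proof}[Proof of Proposition \ref{propzero}]
Let $t_0,\dots,t_g$ be symmetric. Pull-back by $[2]$ multiplies the intersection number $\Lcal_{t_0}\cdots\Lcal_{t_g}$ on $J$ by $4^{g+1}$, by multilinearity. It also multiplies it by $4^g$, by the projection formula. This number is therefore zero.

For $a=(a_1,\dots,a_g)\in\End(J)^g$, consider
\[
s_a:X^g\to J,\qquad (x_1,\dots,x_g)\mapsto\sum_ka_k\,\iota(x_k).
\]
By the projection formula,
\begin{equation}\label{vanish}
s_a^*\Lcal_{t_0}\cdots s_a^*\Lcal_{t_g}=0 .
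\end{equation}
The construction of $\Lcal_t$ applies equally to $J^g$, with a symmetric matrix $T$ in place of $t$. We have $s_a^*\Lcal_t=(\iota^g)^*\Lcal_T$, where $T=(a_k^\dagger ta_l)_{k,l}$. Since $\Lcal_T$ is linear in $T$, the left-hand side of \eqref{vanish} is a polynomial function of $a$. It vanishes on a lattice, and hence on all of $(\End(J)\otimes\R)^g$.

We may therefore take $a_k=e_k$. For $t=e_i$, the matrix $T$ then has a single nonzero entry, equal to $e_i$, in position $(i,i)$. The corresponding line bundle on $X^g$ is $\mathrm{pr}_i^*M_{e_i}$. With $t_0=e_i$ and $t_k=e_k$ for $k\ge1$, equation \eqref{vanish} becomes
\[
0=\mathrm{pr}_i^*M_{e_i}\cdot\prod_{k=1}^g\mathrm{pr}_k^*M_{e_k}
=M_{e_i}^2\prod_{k\ne i}\deg M_{e_k}=2^{g-1}M_{e_i}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $b=\xi$ and put $\xi_a=\omega_a/(2g-2)$, so that $\xi_a$ has degree one and curvature $\mu_v$.

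We first compute $M_1\cdot\xi_a$. The class underlying $M_1$ is $\omega+2\xi=2g\xi$, and its curvature is $2g\mu_v$. Thus $M_1$ differs from $2g\xi_a$ only by constant multiples of the metrics. The total constant can be read from the height of a point $x$. By the adjunction formula $x^2=-\omega_a\cdot x$ for the admissible pairing \cite{Zh93},
\[
h_{M_1}(x)=-(x-\xi_a)^2=2g\;\xi_a\cdot x-\xi_a^2 .
\]
The constant is therefore $-\xi_a^2$, and $M_1\cdot\xi_a=(2g-1)\xi_a^2$.

Now let $D_i=M_{e_i}-2\xi_a$. It has degree zero, class $P_i$ and curvature $2(\mu_{i,v}-\mu_v)$. By \eqref{hodge} and Proposition \ref{propzero},
\[
\langle P_i,P_i\rangle+4\sum_vn_v\,\Ecal_v(\mu_{i,v}-\mu_v)=-D_i^2=4M_{e_i}\cdot\xi_a-4\xi_a^2 .
\]
Since $\sum e_i=1$, the sum of the right-hand sides is
\[
4(2g-1)\xi_a^2-4g\,\xi_a^2=4(g-1)\xi_a^2=\frac{\omega_a^2}{g-1}.\qedhere
\]
\end{proof}

\subsection{Curves of Mordell--Weil rank zero}

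Parshin \cite{Pa} conjectured an upper bound for the self-intersection of the dualising sheaf which is linear in local invariants of $X$ and in the logarithm of the discriminant of $K$. Theorem \ref{thm1} gives a bound of this kind, with no discriminant term, when the points $P_i$ vanish. For finite $v$, let $\delta_v$ be the total length of the stable reduction graph. For archimedean $v$, let $\varphi(X_v)$ be Zhang's invariant \cite[Theorem 1.3.1]{Zh10}.

\begin{Corollary}
Suppose that $X$ has genus $g\ge 2$ and maximal real multiplication over $K$, and that $J(K)$ is finite. Then
\[
\omega_a^2\le4(g-1)\Big(\sum_{v\mid\infty}n_v\,\varphi(X_v)+g\sum_{v\nmid\infty}n_v\,\delta_v\Big).
\]
\end{Corollary}

\begin{proof}
All the $P_i$ are zero. At a finite place, $\mu_{i,v}$ and $\mu_v$ are probability measures on the reduction graph, by Lemma \ref{lempos}. The energy of their difference is at most the largest effective resistance between two points, and this is at most $\delta_v$.

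At an archimedean place, Zhang's spectral formula writes $\varphi(X_v)$ as a sum of non-negative terms indexed by pairs of elements of an orthonormal basis of differentials. For the basis determined by the $e_i$, the diagonal terms alone are at least $\sum_i\Ecal_v(\mu_{i,v}-\mu_v)$.
\end{proof}

\section{Proof of the fourth moment bounds for $X_0(N)$ and $X_1(N)$}\label{secmod}

In this section $K=\Q$. We may assume that $N\ge11$, since there are no cusp forms of weight two otherwise.

Let $f$ be a newform of level $N$ on $X$, and let $f^\rho$ be the newform with complex conjugate coefficients. By multiplicity one, the coefficient field $K_f$ is a simple factor of $\End(J)\otimes\Q$. The given embedding of $K_f$ in $\C$ singles out a simple factor of $K_f\otimes\R$, and hence a central idempotent $t_f$ of $\End(J)\otimes\R$. A positive involution fixes every central idempotent, so $t_f$ is symmetric. It acts on differentials as the orthogonal projection onto the span of $f$ and $f^\rho$. By \eqref{archmeasure},
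\begin{equation}\label{mutf}
\mu_{t_f,\infty}=\tfrac12(\mu_f+\mu_{f^\rho}).
\end{equation}
The reflection $z\mapsto-\bar z$ shows that $A(f^\rho)=A(f)$. On $X_0(N)$ we have $f=f^\rho$, so $t_f$ has rank one.

\subsection{Comparison with the $j$-height}

\begin{proof}[Proof of Proposition \ref{propmod}]
Let $B=j^*\Ocal(1)$, where $\Ocal(1)$ has the metrics which define the standard Weil height. Then $B^2=0$ and $c_1(B)_v=d\,\beta_v$. The bundle $B$ has a section $s$ with divisor $j^*\infty$ and with $-\log\|s\|_v=\log^+|j|_v$. We compute $M_t\cdot B$ by applying \eqref{induction} to this section.

By the Manin--Drinfeld theorem, $\iota$ maps every cusp to a torsion point. Hence $h_{M_t}(j^*\infty)=0$.

Let $v$ be finite. By the theory of the Tate curve, the locus $|j|_v>1$ in $X_v$ is a disjoint union of open discs, each with a root of $q$ as parameter. This is also true when $v$ divides $N$. An open disc contains no point of positive genus and meets no cycle, so it has measure zero for $\mu_v$. By Lemma \ref{lempos}, it also has measure zero for $c_1(M_t)_v$.

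Only the archimedean place remains, so
\[
M_t\cdot B=2r\int\log^+|j|\,d\mu_{t,\infty}.
\]
For $D=M_t/2r-B/d$, this gives
\[
-D^2=\frac2d\int\log^+|j|\,d\mu_{t,\infty}-\frac{M_t^2}{4r^2}.
\]
The inequality now follows from \eqref{hodge} and Lemma \ref{lempos}.

Finally, $\End(J_0(N))\otimes\R$ is a product of real matrix algebras whose minimal idempotents have rank one. So $t_f$ is one of $g$ orthogonal symmetric idempotents, and $M_{t_f}^2=0$ by Proposition \ref{propzero}.
\end{proof}

\subsection{From energy to fourth moment: the archimedean place}

Take $X=X_1(N)$, and let $Y$ be the complement of the cusps in $X(\C)$. It is a hyperbolic surface with no elliptic points, of area $\pi d/3$. Scale $f$ so that $F=y|f|$ satisfies $\int_YF^2=1$ for the hyperbolic area measure. Then $F^2$ is the density of $\mu_f$, and
\begin{equation}\label{norm}
\|f\|_4^4=\frac{\pi d}3\int_YF^4 .
\end{equation}

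\begin{Lemma}\label{lemarch}
We have $\displaystyle\int_YF^4\ll\Ecal_\infty(\mu_{t_f,\infty}-\beta_\infty)+\frac1d$.
\end{Lemma}

\begin{proof}
At each cusp choose a coordinate in which the width is one. The cusp neighbourhoods $\{y>1\}$ are embedded and pairwise disjoint. Let $Y^\circ$ be the complement of the neighbourhoods $\{y>2\}$. Hyperbolic elements of $\SL_2(\Z)$ have trace at least $3$ in absolute value. Hence the injectivity radius on $Y^\circ$ exceeds $3\rho$, for some absolute $\rho>0$.

Choose a maximal $\rho$-separated set of points $z_i$ in $Y^\circ$. The balls $B(z_i,\rho)$ cover $Y^\circ$, and the balls $B(z_i,3\rho)$ are embedded and have bounded overlap. We define a family of Lipschitz functions $u_i:X(\C)\to[0,1]$, with one member for each point $z_i$ and one for each cusp.
\begin{itemize}
\item For a point, $u_i$ equals $1$ on $B(z_i,2\rho)$ and vanishes outside $B(z_i,3\rho)$.
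\item For a cusp, $u_i$ equals $1$ on $\{y\ge3/2\}$ and vanishes outside $\{y>1\}$.
\end{itemize}
They can be chosen with $\Dcal(u_i)\ll1$, and their supports have bounded overlap.

Put $m_i=\int u_i\,d\mu_f$. The mean value inequality gives $F^2\ll m_i$ on $B(z_i,\rho)$. At a cusp, the same inequality for the holomorphic function $f/q$ gives $F^2\ll m_i\,y^2e^{-4\pi y}$ for $y\ge2$. Hence
\begin{equation}\label{local}
\int_YF^4\ll\sum_im_i^2 .
\end{equation}

Let $\nu=\mu_{t_f,\infty}-\beta_\infty$, and put $a_i=\int u_i\,d\nu$ and $b_i=\int u_i\,d\beta_\infty$. By \eqref{mutf}, we have $0\le m_i\le2(a_i+b_i)$.

By bounded overlap, the function $u=\sum a_iu_i$ satisfies $\Dcal(u)\ll\sum a_i^2$. It also satisfies $\int u\,d\nu=\sum a_i^2$. So \eqref{CS} gives
\[
\sum_ia_i^2\ll\Ecal_\infty(\nu).
\]

The lift of $\beta_\infty$ to the upper half-plane is invariant under $\SL_2(\Z)$. It is supported on the translates of a fixed compact set, and each translate has mass $O(1/d)$. A ball of radius $3\rho$ meets $O(1)$ of these translates. The neighbourhood $\{y>1\}$ of a cusp of width $w$ lifts to a translate of the strip $0\le x<w$, $y>w$. This strip meets the support only if $w\ll1$, and then it meets $O(1)$ translates. Thus $b_i\ll1/d$ for every $i$. Since $\sum b_i\ll1$, we obtain $\sum b_i^2\ll1/d$. The lemma now follows from \eqref{local}.
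\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, part 1]
By Proposition \ref{propmod} and \eqref{mutf}, the energy in Lemma \ref{lemarch} is at most $2A(f)/d$. By \eqref{norm}, this gives $\|f\|_4^4\ll A(f)+1$. We conclude by Proposition \ref{propan}.
\end{proof}

\subsection{From energy to fourth moment: the place $p$}

Take $X=X_0(N)$, with $N=pM$ and $p\nmid M$. For $s\in\Sigma$ put $w_s=\#\operatorname{Aut}(s)/2$. Eichler's mass formula gives
\begin{equation}\label{mass}
m:=\sum_s\frac1{w_s}=\frac{p-1}{p+1}\cdot\frac d{12},
\end{equation}
and $\sigma(\{s\})=1/(mw_s)$.

The Deligne--Rapoport model \cite[VI.6.9]{DR} has a reduction graph $\Gamma$ with two vertices. They are joined by one edge of length $\ell_s=w_s\log p$ for each $s\in\Sigma$. The two vertices are the preimages of the Gauss point under $j$, so they carry all of $\beta_p$.

The group $H_1(\Gamma,\Z)$ is identified with the divisors of degree zero on $\Sigma$, compatibly with the Hecke operators of index prime to $N$ \cite[\S3]{Rib}. On $H_1(\Gamma,\R)$, the idempotent $t_f$ is the orthogonal projection onto
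\[
c=\sum_sc_s[s],\qquad c_s=\phi_f(s)/w_s .
\]
By Lemma \ref{lemedge}, the restriction of $\mu_{t_f,p}$ to the open edge $s$ is uniform, of mass
\[
m_s=\frac{c_s^2\,\ell_s}{\sum_{s'}c_{s'}^2\,\ell_{s'}}=\frac{\phi_f(s)^2}{m\,w_s}.
\]

\begin{Lemma}\label{lemp}
We have $\displaystyle\Ecal_p(\mu_{t_f,p}-\beta_p)\ge\frac{\log p}{12\,m}\int_\Sigma\phi_f^4\,d\sigma$.
\end{Lemma}

\begin{proof}
Identify the edge $s$ with $[0,\ell_s]$, and define $u$ on it by $u(x)=m_s\,x(\ell_s-x)/\ell_s$. This function vanishes at both vertices, so
\[
\int u\,d(\mu_{t_f,p}-\beta_p)=\frac16\sum_sm_s^2\ell_s,\qquad\Dcal(u)=\frac13\sum_sm_s^2\ell_s .
\]
By \eqref{CS}, the energy is at least
\[
\frac1{12}\sum_sm_s^2\ell_s=\frac{\log p}{12\,m}\sum_s\frac{\phi_f(s)^4}{m\,w_s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, part 2]
Proposition \ref{propmod}, Lemma \ref{lemp} and \eqref{mass} give
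\[
\int_\Sigma\phi_f^4\,d\sigma\le\frac{12\,m}{\log p}\cdot\frac{2A(f)}d\le\frac{2A(f)}{\log p}.
\]
The local component of $f$ at $p$ is a twist of the Steinberg representation, so $f$ does not have complex multiplication. Proposition \ref{propan} then gives $A(f)\ll\log N$.
\end{proof}

\section{Proof of the analytic estimate}\label{secan}

In this section we prove Proposition \ref{propan}. Let
\[
E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}(\operatorname{Im}\gamma z)^s
\]
be the Eisenstein series of level one, whose residue at $s=1$ is $3/\pi$. On the standard fundamental domain, $\log^+|j(z)|\ll y\ll E(z,s)$ uniformly for $1<s\le2$. Therefore
\begin{equation}\label{AE}
A(f)\ll\int E(z,s)\,d\mu_f .
\end{equation}
From now on we take $s=1+1/\log N$. A superscript $N$ on an $L$-function means that the Euler factors at the primes dividing $N$ are removed.

\subsection{Unfolding}

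Let $\pi$ be the unitary automorphic representation generated by $f$.

\begin{Lemma}\label{lemunfold}
We have $\displaystyle\int E(z,s)\,d\mu_f\ll\frac{L^N(s,\ad\pi)}{L^N(1,\ad\pi)}\,\log N$.
\end{Lemma}

\begin{proof}
Let $\prod_vW_v$ be the Whittaker function of $f$ for the standard additive character, and let $\mathbf K_v$ be the standard maximal compact subgroup of $\GL_2(\Q_v)$. The Rankin--Selberg method \cite[\S19]{Jac} shows that, for $\operatorname{Re}z'>1$, the integral of $E(\cdot,z')$ against $\mu_f$ is a constant multiple of
\[
\Psi(z')=\prod_v\Psi_v(z'),\qquad
\Psi_v(z')=\int_{\mathbf K_v}\int_{\Q_v^\times}\Big|W_v\Big(\begin{pmatrix}a&0\\0&1\end{pmatrix}k\Big)\Big|^2|a|_v^{z'-1}\,d^\times a\,dk .
\]
Each local integral converges at $z'=1$. Comparing residues at $1$ determines the constant:
\[
\int E(z,s)\,d\mu_f=\frac3\pi\cdot\frac{\Psi(s)}{\Res_1\Psi}.
\]

The archimedean factor is the same for all forms of weight two, so $\Psi_\infty(s)\ll\Psi_\infty(1)$. For $p\nmid N$, with the usual normalisation,
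\[
\Psi_p(z')=\zeta_p(z')L_p(z',\ad\pi)/\zeta_p(2z').
\]

Now let $p\mid N$. The principal congruence subgroup of level $N$ is normal in $\mathbf K_p$, so it fixes every translate of $W_p$ by an element $k\in\mathbf K_p$. Invariance under its upper unipotent elements forces the integrand to vanish unless $aN\in\Z_p$. Hence $\Psi_p(s)\le|N|_p^{1-s}\,\Psi_p(1)$, and the product of these factors is $N^{s-1}=e$.

It remains to observe that
\[
\frac{\zeta^N(s)}{\Res_1\zeta^N}=\zeta(s)\prod_{p\mid N}\frac{1-p^{-s}}{1-p^{-1}}
\le\zeta(s)\exp\Big((s-1)\sum_{p\mid N}\frac{\log p}{p-1}\Big)\ll\log N.\qedhere
\]
\end{proof}

\subsection{End of the proof}

Deligne's bound gives $L^N(s,\ad\pi)\le\zeta(s)^3\ll(\log N)^3$. The theorem of Hoffstein and Lockhart \cite{HL}, which rests on Siegel's theorem in the case of complex multiplication, gives $L^N(1,\ad\pi)\gg_\varepsilon N^{-\varepsilon}$. By \eqref{AE} and Lemma \ref{lemunfold}, we obtain $A(f)\ll_\varepsilon N^\varepsilon$.

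Suppose now that $f$ does not have complex multiplication. Then $\ad\pi$ is cuspidal on $\GL_3$, of conductor $N^{O(1)}$. Its $L$-function has the standard zero-free region, and it has no exceptional zero by \cite[Appendix]{HL} and \cite{Ban}. The partial fraction expansion of the logarithmic derivative then gives
\[
\frac{L'}L(x,\ad\pi)\ll\log N\qquad(1\le x\le s).
\]
Removing the Euler factors at $N$ changes this by $O(\sum_{p\mid N}(\log p)/p)$. Integrating from $1$ to $s$, we find that $L^N(s,\ad\pi)\ll L^N(1,\ad\pi)$. Hence $A(f)\ll\log N$. This completes the proof of Proposition \ref{propan}, and with it that of Theorem \ref{thm2}.

\section{Appendix: the curvature of $M_t$ along an edge}

Let $v$ be a finite place, and let $\Gamma\subset X_v$ be the reduction graph of a semistable model, with oriented edges $s$ of lengths $\ell_s$. Give $H=H_1(\Gamma,\R)$ the inner product
\[
(c,c')=\sum_s\ell_s\,c_s\,c_s' .
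\]
The algebra $\End(J)\otimes\R$ acts on $H$, and the Rosati involution corresponds to the adjoint. Let $s^*\in H$ be the vector such that $(s^*,c)=c_s$ for all $c\in H$.

\begin{Lemma}\label{lemedge}
For symmetric $t$, the restriction of $c_1(M_t)_v$ to the open edge $s$ is $2\,(ts^*,s^*)\,dx$. In particular, if $t$ acts on $H$ as the orthogonal projection onto a nonzero vector $c$, this restriction is $2c_s^2\,dx/(c,c)$.
\end{Lemma}

\begin{proof}
Both sides are linear in $t$, so we may assume that $t$ is integral and positive definite.

Let $J^{\rm an}=G^{\rm an}/\Lambda$ be Raynaud's uniformisation. Here $G$ is an extension by a torus of an abelian variety $A$ with good reduction. There is a tropicalisation map $\trop:G^{\rm an}\to H$, which identifies $\Lambda$ with $H_1(\Gamma,\Z)$. The pull-back of $\Lcal_t$ to $G^{\rm an}$ comes from a line bundle on $A$. Its canonical metric is the pull-back of a model metric on $A$, multiplied by $\exp(-(t\trop z,\trop z))$; see \cite[\S4]{Gub}.

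The open annulus in $X_v$ with skeleton $s$ is simply connected, so $\iota$ lifts to $G^{\rm an}$ on it. The composite $\trop\circ\,\iota$ is the tropical Abel--Jacobi map \cite{BR}. It therefore factors through the retraction onto $s$, and it is affine along $s$ with derivative $s^*$.

On this annulus, $c_1(M_t)_v$ is thus a sum of two measures. The first is the second derivative of the quadratic term, which is $2\,(ts^*,s^*)\,dx$. The second is the curvature of a model metric, which is a sum of point masses. By Lemma \ref{lempos}, $c_1(M_t)_v$ is non-negative and bounded by a multiple of $\mu_v$, which has no point masses in the annulus. The second measure is therefore zero.
\end{proof}

\end{document}
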